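\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Rational curves in the fibers of a Lagrangian fibration via monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
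The singular fibers of a Lagrangian fibration are well understood in codimension one. We prove a structure theorem for the fibers in every codimension. For a projective Lagrangian fibration over a smooth base with no multiple fibers in codimension one, the Hamiltonian flows act transitively on each fiber modulo chains of rational curves. The quotient of a fiber by such chains is an abelian variety modulo a countable subgroup, and every fiber of non-zero Euler characteristic is rationally chain connected.

As an application, we prove Voisin's conjecture on coisotropic subvarieties of codimension $i$ for a projective hyper-K\"ahler manifold fibered over $\PP^{n}$, provided that the Fujiki constant of $c_{2i}$ is non-zero. This topological condition holds for all $i$ in every known deformation type.
\end{abstract}

\maketitle

\section{Overview}

Let $\pi :X\to B$ be a projective Lagrangian fibration with fibers of dimension $n$. The smooth fibers are abelian varieties, and a basic problem is to describe the singular ones. For $n=1$ this was done by Kodaira. For $n>1$, the fibers over general points of the discriminant were described by Matsushita \cite{Mat01} and by Hwang and Oguiso \cite{HO09,HO11}; see also Kim \cite{Kim}. Unless such a fiber is multiple, it is obtained by moving a configuration of rational curves by $n-1$ commuting flows.

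Much less is known in higher codimension. There the fibers can be as complicated as the nilpotent cone of a Hitchin system, and they can have components on which all the flows are trivial. The groups acting on these fibers, and their effect on cohomology, have been studied by Ng\^o \cite{Ngo} and by de Cataldo, Kim, and Schnell \cite{dCKS}. In this paper we show that the description by rational curves and flows holds for every fiber (Theorem~\ref{thm: fibers}). The only hypothesis is the absence of multiple fibers in codimension one. This is automatic for a hyper-K\"ahler manifold fibered over $\PP^{n}$, by work of Kim, Oguiso, and Shinder \cite{KOS} and of Kamenova and Verbitsky \cite{KV}.

Our application is to Voisin's conjecture \cite{Voi16} that a projective hyper-K\"ahler manifold contains, for each $i\leq n$, a subvariety of codimension $i$ swept out by constant cycle subvarieties of dimension $i$. For Lagrangian fibrations the case $i=1$ follows from the results in codimension one, and the case $i=n$ is due to Lin \cite{Lin}. We obtain every $i$ for which one characteristic number of $X$ is non-zero (Theorem~\ref{thm: Voisin}). We are not able to remove this last hypothesis.

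The strategy is as follows. After an alteration of the base, a point $b$ is replaced by a divisor $E$ carrying a family of semi-abelian varieties. These groups need not act on the fiber $X_{b}$, but each of them maps onto the set of rational chain classes of $X_{b}$. The part of each group which is collapsed by this map determines a subspace of the first homology of a nearby smooth fiber. We stratify $E$ and prove that the subspace is constant along the strata and across them. It is therefore preserved by the whole local monodromy group. That group is generated by loops around the discriminant, so the case of codimension one forces it to act trivially on the quotient. The periods of the resulting invariant cycles supply the required flows.

\section{Definitions and conjectures}

We work over $\CC$. A \emph{Lagrangian fibration} is a flat projective morphism $\pi :X\to B$ with connected fibers between smooth quasi-projective varieties of dimensions $2n$ and $n$, where $X$ carries an algebraic symplectic form $\sigma$ vanishing on the smooth fibers. (Flatness is automatic \cite{Mat00}.) It has \emph{no multiple fibers in codimension one} if there is no prime divisor $D\subset B$ for which the divisor $\pi^{*}D$ is divisible by an integer $m>1$.

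A holomorphic 1-form $\xi$ on an open subset of $B$ gives a vector field $v_{\xi}=\sigma^{-1}(\pi^{*}\xi)$ whose flow preserves the fibers. On the fiber $X_{b}$ the flow only depends on $\xi (b)$, and these flows commute. We get an action of the vector group $T^{*}_{b}B$ on $X_{b}$, the \emph{Hamiltonian action}. We put
\[
\delta (b)=\max_{x\in X_{b}}\,\bigl(n-\operatorname{rank} d\pi_{x}\bigr),\qquad \Delta_{i}=\{b\in B:\delta (b)\geq i\}.
\]
The set $\Delta_{i}$ is closed, and generic smoothness gives
\begin{equation}\label{eqn: delta regular}
\dim \Delta_{i}\leq n-i .
\end{equation}

\begin{definition}
Two points of $X_{b}$ are in the same \textbf{chain class} if they are joined by a chain of rational curves in $X_{b}$. We write $Q_{b}$ for the set of chain classes of $X_{b}$, and $Q$ for the disjoint union of the $Q_{b}$.
\end{definition}

Thus $X_{b}$ is rationally chain connected when $Q_{b}$ is a point. A chain class is a countable union of subvarieties.

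Now suppose that $X$ is a projective hyper-K\"ahler manifold. Let $S_{i}X$ be the set of points whose orbit under rational equivalence in $X$ has dimension at least $i$. Voisin proved that $\dim S_{i}X\leq 2n-i$, and that a subvariety of $S_{i}X$ of dimension $2n-i$ is algebraically coisotropic with constant cycle leaves \cite[Thm~1.3]{Voi16}.

\begin{conjecture}[Voisin \cite{Voi16}]\label{conj: Voisin}
For $0\leq i\leq n$ we have $\dim S_{i}X=2n-i$.
\end{conjecture}

Besides the cases mentioned above, this is known for several explicit families \cite{Voi16} and for moduli spaces of sheaves on $K3$ surfaces \cite{SYZ}. See \cite{CMP} for the case $i=1$ on deformations of $K3^{[n]}$.

Let $q_{X}$ be the Beauville--Bogomolov form. The \emph{Fujiki constant} $C(c_{2i})$ is the deformation invariant defined by
\begin{equation}\label{eqn: Fujiki}
\int_{X}c_{2i}(X)\,\alpha^{2n-2i}=C(c_{2i})\,q_{X}(\alpha)^{n-i}\qquad \text{for all }\alpha \in H^{2}(X,\CC),
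\end{equation}
see \cite[\S 2]{BS}. For example, $C(c_{2n})$ is the Euler characteristic $e(X)$.

We prove the following two theorems.

\begin{theorem}\label{thm: fibers}
Let $\pi :X\to B$ be a Lagrangian fibration with no multiple fibers in codimension one, and let $b\in B$ be any point.
\begin{enumerate}
\item The Hamiltonian action on $Q_{b}$ is transitive.
\item There are an abelian variety $A_{b}$ of dimension $n-\delta (b)$ and a countable subgroup $\Gamma_{b}$ such that $Q_{b}$ is a torsor under $A_{b}/\Gamma_{b}$.
\item Every chain class in $X_{b}$ has dimension $\delta (b)$. Moreover, every point of $X_{b}$ lies on a subvariety of dimension $\delta (b)$ contained in its chain class.
\item The fiber $X_{b}$ is rationally chain connected if and only if $d\pi$ vanishes at some point of $X_{b}$. This is the case whenever $e(X_{b})\neq 0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm: Voisin}
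Let $\pi :X\to \PP^{n}$ be a Lagrangian fibration of a projective hyper-K\"ahler manifold. Then $\pi^{-1}(\Delta_{i})\subset S_{i}X$ for all $i$. If $C(c_{2i})\neq 0$, then $\pi^{-1}(\Delta_{i})$ has dimension $2n-i$, and so Conjecture~\ref{conj: Voisin} holds for $X$ and $i$. If $e(X)\neq 0$, then $\pi$ has a rationally chain connected fiber.
\end{theorem}

The constants $C(c_{2i})$ are positive for all $i$ in the four known deformation types. They are computed in \cite[\S 4]{COT} for the two infinite series and in \cite[\S 4]{BS} for O'Grady's examples. For a projective hyper-K\"ahler manifold, the base is $\PP^{n}$ whenever it is smooth \cite{Hwang}. The preprint \cite{OA}, which we do not use, removes the smoothness assumption from that statement.

Both the hypothesis on multiple fibers and the smoothness of $B$ are needed in Theorem~\ref{thm: fibers}. Let a finite group $\Phi$ act freely on an abelian variety $A$, and consider
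\[
T^{*}(A/\Phi)\to H^{0}(A,\Omega^{1})/\Phi .
\]
The central fiber is supported on $A/\Phi$. It has no rational curves, and the flows are not transitive on it unless $\Phi$ acts by translations. If $A/\Phi$ is a bielliptic surface, the base is smooth but there are multiple fibers in codimension one. If the linear part of $\Phi$ is non-trivial and contains no pseudo-reflection, there are no such multiple fibers but the base is singular.

\section{Preliminaries and notation.}

The spaces of genus zero stable maps to the fibers of $\pi$ are proper over $B$. It follows that the set of pairs of points in the same chain class is a countable union of Zariski closed subsets of $X\times X$. This lets us treat $Q$ somewhat like a space.

\begin{definition}
A map $\rho :Z\to Q$ from a complex space is \textbf{holomorphic} if, locally on $Z$, it lifts to a holomorphic map to $X$ after a proper surjective base change. A holomorphic map from a variety is \textbf{algebraic} if it lifts to a morphism to $X$ after base change by a surjective morphism of finite type.
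\end{definition}

The locus where two holomorphic maps agree is locally a countable union of closed analytic subsets. Baire's theorem then gives the \emph{identity principle}: two holomorphic maps from a connected manifold to $Q$ which agree on a non-meager set agree everywhere.

The locus where two algebraic maps agree is a countable union of constructible sets. By the identity principle it contains their closures, so it is a countable union of closed subvarieties.

\begin{lemma}\label{lem: rational maps}
Let $Z$ be a smooth variety and let $\varphi :Z\dashrightarrow X$ be a rational map such that $\pi \circ \varphi$ is a morphism. Then $\varphi$ induces an algebraic map $[\varphi]:Z\to Q$ defined on all of $Z$. It is constant on every rational curve, complete or not, in a fiber of $\pi \circ \varphi$.
\end{lemma}

\begin{proof}
Resolve $\varphi$ by a sequence $\widetilde{Z}\to Z$ of blowups with smooth centers. By induction on the number of blowups, every rational map $\PP^{1}\dashrightarrow Z$ lifts to $\widetilde{Z}$, and the fibers of $\widetilde{Z}\to Z$ are rationally chain connected. Both assertions follow.
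\end{proof}

\begin{lemma}\label{lem: primitive}
Let $J$ be an abelian variety and let $\rho :J\to Q$ be an algebraic map which is not invariant under any non-zero abelian subvariety.
\begin{enumerate}
\item The non-constant holomorphic arcs on which $\rho$ is constant cover only a meager subset of $J$.
\item If $Z$ is a connected manifold and $\rho':Z\to Q$ is a holomorphic map with $\rho (J)\subset \rho'(Z)$, then $\dim Z\geq \dim J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\{(a,a'):\rho (a)=\rho (a')\}$ as a countable union of closed subvarieties $R_{k}\subset J\times J$. Every point on such an arc lies on an irreducible algebraic curve $C$ with $C\times C\subset R_{k}$ for some $k$. This condition is closed on the Chow variety. If (1) fails, there is thus a proper irreducible family of connected curves which covers $J$ and on whose members $\rho$ is constant.

By Campana's quotient theorem (\cite{Campana}, \cite[IV.4.16]{Kol96}), there is a proper morphism from a dense open subset of $J$ whose fibers are the classes of the equivalence relation generated by this family. A general fiber is a smooth connected projective variety of positive dimension with trivial normal bundle. The map from $T_{J}$ onto the normal bundle is then a constant matrix, so the fiber is a coset of an abelian subvariety. There are only countably many abelian subvarieties, so for one of them $\rho$ is constant on a non-meager set of cosets. By the identity principle $\rho$ is invariant under it, a contradiction.

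(2) The set $\{(a,z):\rho (a)=\rho'(z)\}$ is a countable union of locally closed submanifolds and it maps onto $J$. By Sard's theorem, one of them is submersive over $J$ at some point. We get a holomorphic map $s$ from an open subset of $J$ to $Z$ with $\rho'\circ s=\rho$. By (1), the general fiber of $s$ is discrete.
\end{proof}

Next we recall some standard facts about the Hamiltonian action (compare \cite{Ngo,dCKS}). Let $G_{b}$ be the Zariski closure of its image in $\Aut^{0}((X_{b})_{\mathrm{red}})$. This is a connected commutative algebraic group. Let $L_{b}$ be its largest connected linear subgroup and put
\[
A_{b}=G_{b}/L_{b},\qquad \Lambda_{b}=\ker \bigl(T_{b}^{*}B\to \Lie A_{b}\bigr).
\]

\begin{lemma}\label{lem: zeros}
The stabilizers of $G_{b}$ on $X_{b}$ are linear, and $L_{b}$ has a fixed point. The field $v_{\xi}$ has a zero on $X_{b}$ if and only if $\xi (b)\in \Lambda_{b}$, and $\dim \Lambda_{b}=\delta (b)$.
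\end{lemma}

\begin{proof}
The stabilizer of $x$ acts linearly on the jets at $x$. For jets of high order, the kernel acts trivially on the components through $x$, and so it fixes a point on each adjacent component. Continuing through the connected fiber shows that the stabilizer is an iterated extension of linear groups. Borel's theorem gives the fixed point of $L_{b}$. The rest follows because $v_{\xi}(x)=0$ exactly when $\xi (b)$ annihilates the image of $d\pi_{x}$.
\end{proof}

In the next two sections we assume that $\pi$ has no multiple fibers in codimension one.

\section{The case of codimension one.}

The following is contained in the work of Hwang and Oguiso \cite{HO09}. We include a short proof.

\begin{proposition}\label{prop: codim one}
Let $d$ be a general point of a divisorial component of the discriminant. Then the Hamiltonian action on $Q_{d}$ is transitive.
\end{proposition}

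\begin{proof}
By \eqref{eqn: delta regular} we have $\delta (d)=1$. Let $\af$ be a complement to $\Lambda_{d}$ in $T_{d}^{*}B$. It has dimension $n-1$, and its non-zero elements give vector fields without zeros on $X_{d}$.

The preimage of a general curve in $B$ is smooth, and its canonical bundle is trivial near each fiber. We regard $X_{d}$ as a divisor in such a preimage. Let $F$ be a component of $X_{d}$, with normalization $F^{\nu}$. By adjunction, $-K_{F^{\nu}}$ is $\QQ$-linearly equivalent to the conductor plus a positive combination of the intersections with the other components.

This effective divisor is non-zero unless $F$ is normal and is the only component. In that case $X_{d}=F$, since the fiber is not multiple, and so $F$ is singular. Its singular locus is $\af$-invariant and hence has dimension at least $n-1$, which contradicts normality. Therefore $K_{F^{\nu}}$ has negative degree on a general complete intersection curve, and $F$ is uniruled by \cite{MM}.

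Let $\widetilde{F}$ be an equivariant resolution of $F$, and let $\widetilde{F}\to F'\to \operatorname{Alb}(\widetilde{F})$ be the Stein factorization of the Albanese map. Since $F$ is uniruled, $\dim F'\leq n-1$. The kernel of $\Aut^{0}(\widetilde{F})\to \operatorname{Alb}(\widetilde{F})$ is linear by the Nishi--Matsumura theorem, so its vector fields have zeros. Hence all $\af$-orbits in $F'$ have dimension $n-1$, and $F'$ is a single orbit. The fibers of $\widetilde{F}\to F'$ are then mutually isomorphic connected curves, which are rational because $F$ is uniruled.

So all points of $F$ lie in one orbit in $Q_{d}$. The proposition follows since $X_{d}$ is connected.
\end{proof}

\section{The case of an arbitrary fiber.}

Fix $b\in B$, and let $B^{\circ}$ be the open set over which $\pi$ is smooth. Let $H$ be the local system on $B^{\circ}$ with stalks $H_{1}(X_{t},\ZZ)$. An ample class on $X$ gives a flat symplectic form on $H_{\RR}$. The kernel of the Hamiltonian action on $X_{t}$ is a lattice $\Pi (H_{t})\subset T^{*}_{t}B$, where up to a universal sign
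\begin{equation}\label{eqn: periods}
\Pi (\gamma)(v)=\int_{\gamma}\iota_{v}\sigma .
\end{equation}
We extend $\Pi$ linearly to $H_{\RR}$. The quotient $T^{*}B^{\circ}/\Pi (H)$ is an abelian scheme, and $\pi^{-1}(B^{\circ})$ is a torsor under it.

Choose a finite Galois extension of $\CC (B)$ over which the generic fiber has a point and the 3-torsion of the abelian scheme is rational. Normalizing and resolving equivariantly, we obtain a projective morphism $f:B'\to B$ from a smooth variety, and a simple normal crossing divisor $\partial \subset B'$, with the following properties:
\begin{itemize}
\item $B'-\partial$ is a Galois \'etale cover of an open subset of $B^{\circ}$;
\item the pullback of $X$ has a section over $B'-\partial$;
\item $E=f^{-1}(b)$ is a union of components of $\partial$.
\end{itemize}
The local monodromies along $\partial$ are unipotent, so the abelian scheme extends uniquely to a semi-abelian scheme $\G \to B'$ \cite[V.6.7]{FC}. Let $\g$ be its Lie algebra. The section gives a rational map $\varphi :\G \dashrightarrow X$, and Lemma~\ref{lem: rational maps} gives
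\[
\rho =[\varphi]:\G \to Q .
\]

We use the standard description of the periods of $\G$, which expresses the fact that $\g$ is the Hodge quotient of Deligne's canonical extension (see \cite[Ch.~III and VI]{FC}). Take a polydisc centered at $y\in B'$ in which $\partial =\{z_{1}\dotsb z_{m}=0\}$, and let $N_{j}$ be the logarithms of monodromy. Then $N_{j}N_{k}=0$ and
\begin{equation}\label{eqn: nilpotent orbit}
\Pi (\gamma ,z)=h(\gamma ,z)+\sum_{j=1}^{m}\frac{\log z_{j}}{2\pi i}\,h(N_{j}\gamma ,z),
\end{equation}
where $h(\gamma ,z)$ is a holomorphic section of $\g$ on the polydisc, linear in $\gamma$.

Put $W_{y}=\sum_{j}N_{j}H_{\RR}$. Its symplectic orthogonal $W_{y}^{\perp}$ is the space of local invariants. The map $h(\cdot ,y)$ identifies $W_{y}^{\perp}$ with $H_{1}(\G_{y},\RR)\subset \g_{y}$, and it identifies $W_{y}$ with $H_{1}(T_{y},\RR)$, where $T_{y}\subset \G_{y}$ is the maximal torus. The induced form on $W_{y}^{\perp}/W_{y}$ polarizes $\G_{y}/T_{y}$.

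\begin{definition}
For $y\in B'$, let $\kk_{y}$ be the space of $v\in \g_{y}$ such that
\[
\rho (g+\exp (cv))=\rho (g)\qquad \text{for all }g\in \G_{y}\text{ and }c\in \CC .
\]
Let $q_{y}:H_{\RR}\to \g_{y}/\kk_{y}$ be induced by $h(\cdot ,y)$. Its kernel $M_{y}$ is the space of \textbf{collapsed cycles} at $y$.
\end{definition}

Since $\rho$ is algebraic, it is invariant under the Zariski closure of $\exp \kk_{y}$. So $\kk_{y}$ is the Lie algebra of a connected algebraic subgroup $K_{y}$, which contains $T_{y}$ by Lemma~\ref{lem: rational maps}. The quotient
\[
J_{y}=\G_{y}/K_{y}
\]
is an abelian variety, and Lemma~\ref{lem: primitive} applies to the induced map $\rho :J_{y}\to Q$.

A change of coordinates or of branch changes $h(\gamma ,y)$ by an element of $\Lie T_{y}$, so $q_{y}$ is well defined. It is already surjective on $W_{y}^{\perp}$. Its kernel contains $W_{y}$ and is therefore preserved by local monodromy. Thus $M_{y}$ is a sub-local system of $H_{\RR}$ near $y$, of corank $2\dim J_{y}$.

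\subsection{Limits of sections.}

The next lemma computes $\rho$ on sections which do not extend across $\partial$.

\begin{lemma}\label{lem: limits}
Let $(C,0)\to (B',y)$ be a morphism from a smooth curve with $C-0$ mapping to $B'-\partial$, and let $t$ be a local coordinate at $0$. Let $x$ be an algebraic section of $\G$ over $C-0$. After a finite base change, $x$ can be written near $0$ as
\begin{equation}\label{eqn: section}
x(t)=\exp \Bigl(s(t)+\frac{\log t}{2\pi i}\,\Pi (\lambda ,t)\Bigr)
\end{equation}
with $s$ holomorphic and $\lambda \in W_{y}\cap H$. For any such expression, the point $\lim_{t\to 0}\varphi (x(t))$ lies in the chain class $\rho (\exp s(0))$.
\end{lemma}

\begin{proof}
The pullback $\G_{C}$ is the identity component of the N\'eron model \cite[\S 7.4]{BLR}, so a multiple $rx$ extends to a section of $\G_{C}$. Hence $x=\exp (s_{1}+\frac{1}{r}\Pi (\gamma))$ with $s_{1}$ holomorphic and $\gamma \in H$. Taking an $r$th root of $t$ and using \eqref{eqn: nilpotent orbit} gives \eqref{eqn: section}.

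For the second assertion, put $t=uw$ on a small bidisc with coordinates $u,w$. Let $\varphi_{x}:\G_{C}\dashrightarrow X$ be the rational map $g\mapsto \varphi (x+g)$. For $uw\neq 0$ define
\[
\Psi (u,w)=\varphi \Bigl(\exp \Bigl(s(t)+\frac{\log u}{2\pi i}\Pi (\lambda ,t)\Bigr)\Bigr)=\varphi_{x}\Bigl(\exp \Bigl(-\frac{\log w}{2\pi i}\Pi (\lambda ,t)\Bigr)\Bigr).
\]
The two formulas show that $\Psi$ is meromorphic for $u\neq 0$ and for $w\neq 0$. By Levi's theorem it is meromorphic on the bidisc. Its indeterminacy is resolved by blowing up points, and the exceptional curves are rational and map to one fiber of $\pi$. So $\Psi$ induces a holomorphic map $[\Psi]$ from the bidisc to $Q$.

On the punctured axis $w=0$, the argument of $\varphi$ moves in the $T_{y}$-orbit of $\exp s(0)$. By Lemma~\ref{lem: rational maps}, $[\Psi]$ has the constant value $\rho (\exp s(0))$ there. Likewise, on the punctured axis $u=0$ it has the constant value $[\varphi_{x}](0)$, which is the class of $\lim \varphi (x(t))$. By the identity principle, both values equal $[\Psi](0,0)$.
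\end{proof}

\begin{lemma}\label{lem: properties}
Let $y\in B'$.
\begin{enumerate}
\item The map $\rho :J_{y}\to Q_{f(y)}$ is surjective. Consequently, $\dim J_{y}$ only depends on $f(y)$.
\item This map is invariant under translation by $\exp q_{y}(\gamma)$ for all $\gamma \in H$.
\item The space $\kk_{y}$ does not depend on the section used to define $\varphi$. In particular, the Galois group permutes the spaces $\kk_{y}$, and also the spaces $M_{y}$.
\item A holomorphic 1-form near $f(y)$ defines a holomorphic section of $\g$ near $y$. The resulting map $T^{*}_{f(y)}B\to \g_{y}/\kk_{y}$ is surjective if and only if the Hamiltonian action on $Q_{f(y)}$ is transitive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By flatness, the part of $X\times_{B}B'$ over $B'-\partial$ is dense. So every point of $X_{f(y)}$ is a limit as in Lemma~\ref{lem: limits}. The statement on dimensions follows from Lemma~\ref{lem: primitive}(2).

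(2) Given $g\in \G_{y}$, choose $C$ and a section $x=\exp s$ of $\G_{C}$ through $g$. We also have $x=\exp (s+\Pi (\gamma))$. By \eqref{eqn: nilpotent orbit} this is a second expression of the form \eqref{eqn: section}, whose holomorphic part at $0$ is $s(0)+h(\gamma ,y)$ modulo $\Lie T_{y}$. Apply Lemma~\ref{lem: limits} to both expressions.

(3) Changing the section replaces $\varphi$ by $\varphi_{x}$ for a rational section $x$ of $\G$. Restrict $x$ to a general curve through $y$ and write it in the form \eqref{eqn: section}. Applying Lemma~\ref{lem: limits} to the sum of $x$ and a section through $g$, we get $[\varphi_{x}](g)=\rho (g+\exp s(0))$. So $\rho |_{\G_{y}}$ only changes by a translation.

(4) Let $\xi$ be the form. It is a section of $\g$ away from $\partial$, and it suffices to check that it is holomorphic on each small disc transverse to the smooth locus of $\partial$. Over such a disc, our section of $X$ extends by properness. Moving it by the flow of $v_{\xi}$ for time $c$ gives another holomorphic section. Thus $\exp (c\xi)$ is a point of the abelian variety over the field of convergent Laurent series.

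The component group of the N\'eron model is finite and $c$ is arbitrary, so $\exp (c\xi)$ extends to a section of $\G$ for every $c$. Hence $c\xi =s_{c}+\Pi (\gamma_{c})$ with $s_{c}$ holomorphic and $\gamma_{c}\in H$. Two different values of $c$ have the same $\gamma_{c}$, and subtracting shows that $\xi$ is holomorphic.

By the identity principle, $\rho$ intertwines translation by $\exp \xi$ with the flow of $v_{\xi}$. Let $V\subset \g_{y}/\kk_{y}$ be the image of $T^{*}_{f(y)}B$. Then $\rho (\exp V)$ is a Hamiltonian orbit in $Q_{f(y)}$. If $V=\g_{y}/\kk_{y}$, this orbit is everything by (1). The converse is Lemma~\ref{lem: primitive}(2).
\end{proof}

We also need to know that collapsed cycles specialize. A \emph{stratum} of a polydisc as above is a set
\[
S=\{z_{j}=0\text{ for }j\in I,\ \ z_{j}\neq 0\text{ for }j\in \{1,\dotsc ,m\}-I\}.
\]

\begin{lemma}\label{lem: specialization}
Let $S$ be a stratum of a polydisc centered at $y$, and let $\gamma$ be a flat section of $H_{\RR}$. If $\gamma \in M_{z}$ for all $z$ in a non-empty open subset of $S$, then $\gamma \in M_{y}$.
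\end{lemma}

\begin{proof}
For $z\in S$, the class $q_{z}(\gamma)$ is represented by
\[
h(\gamma ,z)+\sum_{j\leq m,\ j\notin I}\frac{\log z_{j}}{2\pi i}\,h(N_{j}\gamma ,z).
\]
One branch of this expression lies in $\kk_{z}$ on an open set. By the identity principle over the universal cover of $S$, all branches lie in $\kk_{z}$ for all $z\in S$. Taking differences of branches, we get $h(N_{j}\gamma ,z)\in \kk_{z}$ for $j\notin I$, and therefore $h(\gamma ,z)\in \kk_{z}$. The identity principle extends the last relation to the closure of $S$, which contains $y$.
\end{proof}

\subsection{Transitivity of the Hamiltonian action.}

The main step is the following rigidity statement.

\begin{proposition}\label{prop: rigidity}
The space $M_{y}$ is locally constant as $y$ moves in a stratum contained in $E$.
\end{proposition}

We prove it in \S\ref{subsec: rigidity}. We first deduce Theorem~\ref{thm: fibers}(1), in three steps.

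\emph{Step 1: the collapsed cycles form a local system near $b$.} Let $y\in E$ and let $z\in E$ be close to $y$. Proposition~\ref{prop: rigidity} and Lemma~\ref{lem: specialization} give $M_{z}\subset M_{y}$. The two have the same rank by Lemma~\ref{lem: properties}(1), so they are equal.

The germs $M_{y}$ therefore glue to a sub-local system on the complement of $\partial$ in a neighborhood of $E$. By Lemma~\ref{lem: properties}(3), it is Galois invariant after shrinking. Since $f$ is proper, it descends to the complement of a proper analytic subset in a small ball $U$ around $b$. The fundamental group of this complement surjects onto that of $U^{\circ}=U\cap B^{\circ}$. We thus get a sub-local system
\[
M\subset H_{\RR}|_{U^{\circ}}
\]
whose germ at each $y\in E$ is $M_{y}$.

\emph{Step 2: the monodromy of $H_{\RR}/M$ is trivial.} We may assume that every component of the discriminant in $U$ contains $b$. Since $U$ is a simply connected manifold, $\pi_{1}(U^{\circ})$ is normally generated by meridians of the divisorial components. Let $D$ be one of these, and let $\widetilde{D}\subset f^{-1}(U)$ be an irreducible divisor mapping onto $D$. It contains a point $y\in E$.

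Near a general point $z\in \widetilde{D}$, the map $f$ is the quotient by the cyclic inertia group. Let $\mathsf{T}$ be the monodromy around $D$ at $f(z)$. For a suitable generator $\iota$ of the inertia group, Lemma~\ref{lem: properties}(3) and the naturality of $q_{z}$ give
\[
q_{z}(\mathsf{T}\gamma)=\iota \cdot q_{z}(\gamma).
\]
By Proposition~\ref{prop: codim one} and Lemma~\ref{lem: properties}(4), the space $\g_{z}/\kk_{z}$ is spanned by the values of 1-forms on $B$. These give $\iota$-invariant sections of $\g$, so $\iota$ acts trivially on $\g_{z}/\kk_{z}$. Thus $(\mathsf{T}-1)H_{\RR}\subset M_{z}$ for general $z\in \widetilde{D}$. Taking $z$ near $y$ and applying Lemma~\ref{lem: specialization}, we get $(\mathsf{T}-1)H_{\RR}\subset M$, as required.

\emph{Step 3: invariant cycles give flows.} By Step 2, the symplectic orthogonal $M^{\perp}$ consists of cycles invariant under $\pi_{1}(U^{\circ})$. Fix $y\in E$. We claim that
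\begin{equation}\label{eqn: iso}
q_{y}:M^{\perp}\to \g_{y}/\kk_{y}
\end{equation}
is an isomorphism. The dimensions agree, so we must show that $M\cap M^{\perp}=0$. Since $W_{y}\subset M$, we have $M^{\perp}\subset W_{y}^{\perp}$. The quotient $(M\cap W_{y}^{\perp})/W_{y}$ is the homology of the abelian subvariety $K_{y}/T_{y}$, on which the polarization is non-degenerate. So $M\cap M^{\perp}\subset W_{y}$. Finally, $M+W_{y}^{\perp}=H_{\RR}$ gives $M^{\perp}\cap W_{y}=0$. This proves the claim.

Let $\gamma \in M^{\perp}$. We show that the 1-form $\Pi (\gamma)$ extends holomorphically from $U^{\circ}$ to $U$. Let $\omega$ be a K\"ahler form on $X$. The local invariant cycle theorem \cite[6.2.9]{BBD} says that for small $U$, every invariant class in the cohomology of a smooth fiber comes from $\pi^{-1}(U)$. Together with hard Lefschetz, it gives a closed 1-form $\eta$ on $\pi^{-1}(U)$ such that $\omega^{n-1}\wedge \eta$ is Poincar\'e dual to $\gamma$ on the smooth fibers. The current
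\[
\pi_{*}\bigl(\sigma \wedge \omega^{n-1}\wedge \eta^{0,1}\bigr)
\]
is $\overline{\partial}$-closed of type $(1,0)$, so it is a holomorphic 1-form on $U$. Since $\sigma$ vanishes on the fibers, its value on a tangent vector $v$ at $t\in U^{\circ}$ is
\[
\int_{X_{t}}\iota_{v}\sigma \wedge \omega^{n-1}\wedge \eta^{0,1}=\int_{X_{t}}\iota_{v}\sigma \wedge \omega^{n-1}\wedge \eta =\pm \int_{\gamma}\iota_{v}\sigma .
\]
By \eqref{eqn: periods}, it extends $\pm \Pi (\gamma)$.

As $\gamma$ is invariant, the image of this form in $\g_{y}/\kk_{y}$ is $q_{y}(\gamma)$. By \eqref{eqn: iso}, the map $T_{b}^{*}B\to \g_{y}/\kk_{y}$ is surjective. Theorem~\ref{thm: fibers}(1) now follows from Lemma~\ref{lem: properties}(4).

\subsection{Proof of Proposition~\ref{prop: rigidity}.}\label{subsec: rigidity}

Let $S\subset E$ be a connected stratum of the normal crossing divisor $\partial$. The toric rank of $\G$ is constant on $S$, so the quotients $\G_{y}/T_{y}$ form an abelian scheme over $S$.

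We first show that the subspaces $H_{1}(K_{y}/T_{y},\QQ)$ of its homology are locally constant. On a small ball in $S$ they take countably many values, so they equal a fixed subspace $V$ on a non-meager set. If $\gamma$ represents an element of $V$, then $h(\gamma ,y)\in \kk_{y}$ on that set. By the identity principle this holds on the whole ball. So $V\subset H_{1}(K_{y}/T_{y},\QQ)$ throughout the ball, and equality holds by Lemma~\ref{lem: properties}(1).

It follows that the $K_{y}/T_{y}$ form an abelian subscheme and that the $J_{y}$ form an abelian scheme $\J \to S$. It carries an algebraic map $\rho :\J \to Q_{b}$ which is surjective on each fiber.

Let $\gamma \in H$. We will show that
\[
q_{y}(\gamma)\in \Lie J_{y}=H_{1}(J_{y},\RR)
\]
is a flat section, which implies the proposition. It suffices to do this along a smooth algebraic curve $C\subset S$. Fix a rational vector field on $C$, and shrink $C$ so that it has no zeros or poles. Call a holomorphic lift of this field to an open subset of $\J_{C}$ \emph{level} if $\rho$ is constant on its trajectories.

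Level lifts are unique. Indeed, if $\theta_{1}$ and $\theta_{2}$ are level, then flowing forward along $\theta_{1}$ and back along $\theta_{2}$ for the same time traces out an arc in a fiber $J_{y}$. The map $\rho$ is constant on this arc, and the initial tangent vector is $\theta_{1}-\theta_{2}$. By Lemma~\ref{lem: primitive}(1), $\theta_{1}=\theta_{2}$.

Next we construct a level lift. Fix $y_{1}\in C$. The set
\[
\{(a,a')\in \J_{C}\times J_{y_{1}}:\rho (a)=\rho (a')\}
\]
is a countable union of subvarieties and it maps onto $\J_{C}$. So it contains a subvariety which is generically finite and dominant over $\J_{C}$. Over a dense Zariski open set, this is the graph of a multi-valued algebraic map to $J_{y_{1}}$, whose branches $s$ satisfy $\rho \circ s=\rho$.

By Lemma~\ref{lem: primitive}(1), the restriction of a branch to a fiber $J_{y}$ is generically a local isomorphism. The fibers of $s$ are thus generically curves transverse to the $J_{y}$, and they define a level lift. By uniqueness all the branches define the same lift. We obtain a level lift $\theta$ which is a rational vector field on $\J_{C}$.

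Consider the local holomorphic section $\nu (y)=\exp q_{y}(\gamma)$ of $\J_{C}$. By Lemma~\ref{lem: properties}(2), translation by any multiple of $\nu$ preserves $\rho$. By uniqueness it preserves $\theta$.

Use the flat real structure to write $\J_{C}$ locally as the product of a fixed real torus with a disc. Fix a general point $y\in C$ and a real tangent vector $\tau$ at $y$. Away from the poles of $\theta$, the lift of $\tau$ determined by $\theta$ has the form $(F(a),\tau)$. Here $F$ is a continuous function on a dense open subset of $J_{y}$, with values in $H_{1}(J_{y},\RR)$. Invariance under translation by $k\nu$ says that
\[
F(a+k\nu (y))=F(a)+k\,\partial_{\tau}\nu
\]
whenever both sides are defined. Since $J_{y}$ is compact, there is a sequence of integers $k\to \infty$ with $k\nu (y)\to 0$. Along it the left side tends to $F(a)$, which forces $\partial_{\tau}\nu =0$. By continuity this holds at every point of the original curve. So $q_{y}(\gamma)$ is flat. \qed

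\subsection{The remaining parts of Theorem~\ref{thm: fibers}.}

The orbits of $L_{b}$ are connected by rational curves, so $L_{b}$ acts trivially on $Q_{b}$. By part (1), $Q_{b}$ is a torsor under $A_{b}/\Gamma_{b}$ for a subgroup $\Gamma_{b}$, and $\Gamma_{b}$ is a countable union of closed subvarieties.

Suppose that $\Gamma_{b}$ is uncountable. Then it contains a curve, and hence a non-zero abelian subvariety $A'$. Let $x$ be a fixed point of $L_{b}$. The orbit map $o:A'\to X_{b}$ through $x$ is finite by Lemma~\ref{lem: zeros}, and its image lies in one chain class. So over some variety dominating $A'$, there is a family of chains of $\PP^{1}$'s joining $x$ to $o(a)$. After a further dominant base change the family is trivial, and then the pullback of $o$ is null-homotopic. Thus $o$ is zero on $H_{1}(A',\QQ)$.

Now choose loops $\lambda ,\mu$ in $A'$ on which the pullback of an ample class pairs non-trivially, and lift $\lambda$ to a loop $\widetilde{\lambda}$ in $G_{b}$. The image of $\widetilde{\lambda}\times o(\mu)$ under the action map $G_{b}\times X_{b}\to X_{b}$ has non-zero degree. It is also zero in rational homology, since $o(\mu)$ is. This contradiction shows that $\Gamma_{b}$ is countable.

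Let $\af$ be a complement to $\Lambda_{b}$. It injects into $\Lie A_{b}$, and $\exp (\af)+\Gamma_{b}=A_{b}$ by part (1). Hence $\dim A_{b}=\dim \af =n-\delta (b)$, which proves (2).

If a subvariety $Z$ lies in a chain class, then the action map $\af \times Z\to X_{b}$ has countable fibers. So $\dim Z\leq \delta (b)$. Conversely, let $F$ be a component of $X_{b}$. The intersection of $F$ with a fixed chain class is a countable union of irreducible closed $L_{b}$-invariant subvarieties $Z_{k}$. Each $G_{b}\cdot Z_{k}$ is closed because $A_{b}$ is proper, and has dimension at most $\dim Z_{k}+n-\delta (b)$. These sets cover $F$ by part (1). So $F=G_{b}\cdot Z_{k}$ for some $Z_{k}$ of dimension $\delta (b)$, which proves (3).

By (2), the set $Q_{b}$ is a point exactly when $\delta (b)=n$. Otherwise $A_{b}\neq 0$, and we argue as in \cite{Beauville}. An element of $G_{b}$ whose image in $A_{b}$ has infinite order acts without fixed points, by Lemma~\ref{lem: zeros}. It is homotopic to the identity, so $e(X_{b})=0$ by the Lefschetz fixed point theorem. This proves (4). \qed

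\section{Bringing in the Chern classes}

We now let $\pi :X\to \PP^{n}$ be as in Theorem~\ref{thm: Voisin}. By \cite[Thm~1.1]{KOS} or \cite{KV}, it has no multiple fibers in codimension one. Points in the same chain class are rationally equivalent, so Theorem~\ref{thm: fibers}(3) gives
\[
\pi^{-1}(\Delta_{i})\subset S_{i}X .
\]
The rest of Theorem~\ref{thm: Voisin} follows from Theorem~\ref{thm: fibers}(4) and the next proposition. The link between the Chern classes of $X$ and the rank stratification of $d\pi$ is due to Voisin \cite{Voi23}. We give a direct proof of the form of it that we need.

\begin{proposition}\label{prop: Chern}
If $C(c_{2i})\neq 0$, then $\dim \Delta_{i}=n-i$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{eqn: delta regular}, a general linear subspace $P\subset \PP^{n}$ of dimension $i$ misses $\Delta_{i}$ and meets each $\Delta_{j}$ in dimension at most $i-j$. Its preimage $Y$ is smooth of dimension $n+i$. Let $\ell =\pi^{*}c_{1}(\O (1))$, and let $\omega$ be an ample class. We evaluate
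\[
\mathsf{I}=\int_{Y}c_{2i}\bigl(T_{Y}\otimes \pi^{*}\O (2)\bigr)\,\omega^{n-i}
\]
in two ways.

The odd Chern classes of $X$ vanish rationally. So $\mathsf{I}$ is a linear combination of the numbers
\[
\int_{X}c_{2j}(X)\,\ell^{\,n+i-2j}\,\omega^{n-i},\qquad 0\leq j\leq i,
\]
in which the term $j=i$ has coefficient one. We have $q_{X}(\ell)=0$ and $q_{X}(\ell ,\omega)\neq 0$. Substituting $\alpha =t\ell +\omega$ in \eqref{eqn: Fujiki} and comparing powers of $t$, we see that the terms with $j<i$ vanish and that the last is a non-zero multiple of $C(c_{2i})$. Thus $\mathsf{I}\neq 0$.

For the second evaluation, put $k=n-i+1$. Choose general sections $\xi_{1},\dotsc ,\xi_{k}$ of the globally generated bundle $\Omega^{1}_{\PP^{n}}(2)$. On $V=Y\times \PP^{k-1}$, with homogeneous coordinates $u_{j}$ on the second factor, consider the bundle and section
\[
\E =\bigl(T_{Y}\otimes \pi^{*}\O (2)\bigr)\boxtimes \O (1),\qquad s=\sum_{j}u_{j}v_{\xi_{j}} .
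\]
Then $\dim V=2n$, the rank of $\E$ is $n+i$, and $\mathsf{I}=\int_{V}c_{n+i}(\E)\,\omega^{n-i}$.

By Lemma~\ref{lem: zeros}, the zeros of $s$ lie over the pairs $(b,[u])\in P\times \PP^{k-1}$ with $\sum u_{j}\xi_{j}(b)\in \Lambda_{b}$. Where $\delta (b)=j$, this imposes $n-j$ conditions on a space of dimension at most $(i-j)+(n-i)$. As the sections are general, there are finitely many such pairs.

Let $\widetilde{V}\to V$ be the functorial principalization of the ideal of $s$ \cite[Ch.~3]{Kol07}. On $\widetilde{V}$, the section defines a line subbundle $\O (\sum m_{D}D)\subset \E$ with quotient $\E'$. Each $D$ is smooth and projective of dimension $2n-1$, and lies over one pair $(b,[u])$. We get
\[
\mathsf{I}=\sum_{D}m_{D}\int_{D}c_{n+i-1}(\E')\,\omega^{n-i}.
\]

Fix $D$. Since $\delta (b)<i$, there are $k$ functions near $b$ whose differentials are independent modulo $\Lambda_{b}$. Their Hamiltonian vector fields commute, are tangent to $Y$, and are independent at every point of $X_{b}$. Their flows act on $\E$ and preserve $s$. So they lift to $\widetilde{V}$ near $D$, preserve $D$, and act on $\E'$. Hence $D$ has a non-singular foliation of rank $k$ along which $\E'|_{D}$ has a holomorphic connection.

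We conclude with Bott's vanishing argument \cite{BB}. The Atiyah class of $\E'|_{D}$ comes from $H^{1}(D,\mathcal{N}^{*}\otimes \mathcal{E}nd\,\E')$, where $\mathcal{N}$ is the normal bundle of the foliation. The rank of $\mathcal{N}$ is $2n-1-k=n+i-2$. So $c_{n+i-1}(\E'|_{D})=0$, and $\mathsf{I}=0$. This is a contradiction.
\end{proof}

\section{Prospects for removing the hypothesis on $c_{2i}$}

The Fujiki constants enter only through Proposition~\ref{prop: Chern}. Conjecture~\ref{conj: Voisin} for all Lagrangian fibrations over $\PP^{n}$ would thus follow from a positive answer to a question which no longer mentions zero-cycles.

\begin{question}
Let $\pi :X\to \PP^{n}$ be a Lagrangian fibration of a projective hyper-K\"ahler manifold. Is $\dim \Delta_{i}=n-i$ for every $i$? In particular, does $d\pi$ vanish at some point of $X$?
\end{question}

Beckmann and Song \cite{BS} expect the Fujiki constants of Chern classes to be positive, which would suffice. For $i=n$ this is the assertion that $e(X)>0$. By Theorem~\ref{thm: fibers} and \eqref{eqn: delta regular}, there are finitely many rationally chain connected fibers, and $e(X)$ is the sum of their Euler characteristics.

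Positivity cannot be proved by a purely local study of these fibers. For the $SL_{2}$ Hitchin system in odd degree on a curve of genus two, the nilpotent cone has Euler characteristic $-32$ \cite{Hitchin}. A proof would therefore have to use the compactness of $X$.

\end{document}
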